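\documentclass[letterpaper,11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[DIV15]{typearea}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\one}{\mathbf{1}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\TR}{\widetilde{\mathcal{T}}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
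\newcommand{\su}{\mathsf{u}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\step}{\mathrm{step}}
\newcommand{\Ai}{\mathrm{Ai}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title[Higher spin exclusion processes with arbitrary initial data]{Higher spin exclusion processes with arbitrary initial data and negative $q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Fredholm determinant formula of Corwin and Petrov for the higher spin exclusion process from step initial data and positive $q$ to arbitrary initial data and $0<|q|<1$. The $e_q$-Laplace transform becomes an explicit contour integral of Fredholm determinants, and we show that one determinant of the same type does not suffice. For spin parameter $|\nu|<1$ we then prove that the multipoint distributions converge, for general deterministic initial data and at every density, to the Fredholm determinants which define the KPZ fixed point. This includes negative $q$, where the process has no monotone coupling, and there it yields Tracy--Widom fluctuations and the hydrodynamic limit. The key tool is a bounded, complex-valued self duality. From it we build martingales which take the place of both couplings and steepest descent.
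\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Exactly solvable particle systems in the Kardar--Parisi--Zhang (KPZ) class are usually studied in two stages. For systems which are not determinantal, each stage comes with a restriction:
\begin{enumerate}
\item Algebraic methods produce a Fredholm determinant, but only for a few special initial data.
\item Probabilistic methods carry the resulting asymptotics over to general initial data, but they rely on some form of monotonicity.
\end{enumerate}

In this paper we address both restrictions for the higher spin exclusion process of Corwin and Petrov \cite{CP16}. This process depends on parameters $q,\nu,\al$. The main formula of that paper, \cite[Theorem 4.2]{CP16}, expresses the $e_q$-Laplace transform of the position of a particle as a Fredholm determinant, for step initial data and $q,\nu\in[0,1)$. The process also exists for $q\in(-1,0)$, and the formula in that range was left open in \cite[Section 5.1]{CP16}. For negative $q$ the jump probability of a particle oscillates as a function of the gap ahead of it, so the dynamics is not monotone. We prove the following.
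\begin{enumerate}
\item For every initial configuration and for both signs of $q$, the $e_q$-Laplace transform is an explicit contour integral of Fredholm determinants (Theorem \ref{t.fred}). There is one integration variable for each hole of the initial configuration, so step data gives back a single determinant.
\item For $|\nu|<1$, for both signs of $q$, and for general deterministic initial data, the multipoint distributions converge under KPZ scaling to those of the KPZ fixed point (Theorem \ref{t.kpz}).
\end{enumerate}
The first result has a short proof, and most of the paper is devoted to the second. The remaining values $\nu\le-1$ are covered by the first result but not by the second.

Let us compare with earlier work. The step data formulas go back to \cite{BCS14} in the case of $q$-TASEP. They have been extended to inhomogeneous parameters \cite{BP18,OP17} and to stationary data \cite{IMS20}, always for $q\geq 0$. For other data the spectral theory of \cite{BCPS15} gives moments in terms of a transform of the initial configuration, which is evaluated there for step and half-stationary data. Our proof of Theorem \ref{t.fred} combines the step formula with the orthogonality theorem of Borodin and Petrov \cite{BP18}. One-point asymptotics for $q\ge0$ were obtained by steepest descent in \cite{FV15,Bar15,Vet15,OP17,IMS20}. The KPZ fixed point was constructed by Matetski, Quastel and Remenik \cite{MQR21}. Convergence to it was proved for some polymer models in \cite{Vir20}, and for ASEP and the stochastic six-vertex model in \cite{ACH24}; all of these are monotone. We are not aware of an earlier asymptotic result for the present process with $q<0$.

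Our proof of convergence runs as follows. The process is dual to its own reflection, with respect to a complex-valued functional which is bounded by one and is close to the indicator that one configuration lies ahead of the other. Iterating this duality produces exact eigenfunctions, namely partition functions of $k$ random walks which softly avoid one another and the height function. These converge to the $k\times k$ minors of the Brownian scattering transform of \cite{MQR21}. An optional stopping argument then lets us sum the Fredholm series of \cite{MQR21} under the expectation.

Several ingredients have antecedents. The linear evolution of the scattering transform is the central discovery of \cite{MQR21}. The idea of identifying the KPZ fixed point by testing against non-intersecting Brownian motions is due to Vir\'ag \cite{Vir20}, who takes steepest descent asymptotics as an input. Our eigenrelation for $k=1$ is an analog of an identity in last passage percolation \cite{Rai00,EJS20}. Our duality functional is obtained by pairing two copies of the functional of \cite{CP16}, a device used for other systems in \cite{CFG21}.

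\subsection{Outline}
Section \ref{s.process} concerns the process itself. Section \ref{s.def} gives the definitions, Section \ref{s.dual} proves the duality and an approximate variational formula, and Section \ref{s.eigen} constructs the eigenfunctions.

Section \ref{s.laplace} proves the $e_q$-Laplace transform formula. It uses only Section \ref{s.def}.

Section \ref{s.asym} proves convergence to the KPZ fixed point, first for localized initial data and then in general.

Section \ref{s.spec} specializes the results and describes the case which remains open.

Appendix \ref{s.fp} recalls the KPZ fixed point and shows that the minors of the scattering transform identify it.

\section{The $J=1$ higher spin exclusion process}\label{s.process}

\subsection{Definitions}\label{s.def}

We write $(a;q)_n=\prod_{i=0}^{n-1}(1-aq^i)$, $q^\infty=0$ and $a_+=\max(a,0)$. The positive constants $c,C$ may change from line to line.

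\begin{definition}[Parameters]
Real parameters $(q,\nu,\al)$ are \emph{admissible} if
$$0<|q|<1,\qquad \al>0,\qquad 1+q\al>0,\qquad \nu,\,q\nu\in[-\al,1).$$
For $g\in\Z_{\ge0}\cup\{\infty\}$ define a matrix with rows and columns indexed by $\{0,1\}$,
$$
p_g=\frac1{1+\al}\begin{pmatrix}1+\al q^g&\al(1-q^g)\\ 1-\nu q^g&\al+\nu q^g\end{pmatrix}.
$$
\end{definition}

The entry $p_g(j,j')$ is the vertex weight $L^{(1)}_\al(g,j;g+j-j',j')$ of \cite{CP16}. Apart from boundary cases, admissibility is exactly the condition that all $p_g$ be stochastic when $0<|q|<1$. It corresponds to cases (1) and (2) of \cite[Proposition 2.3]{CP16}, and is somewhat wider.\footnote{In case (2) one must add the condition $\nu\ge-\al$, so that $p_0(1,1)\ge0$.}

\begin{definition}[Exclusion process]
A \emph{configuration} is a nonincreasing function $\la:\Z\to\Z\cup\{+\infty\}$. Particle $n$ sits at $x_n=\la_n-n$, and the gap ahead of it is $g_n=\la_{n-1}-\la_n$, with $g_n=\infty$ if $\la_{n-1}=+\infty$. The transition operator $\TT=\TT_\al$ replaces $\la$ by $\la+j$, where $(j_n)_{n\in\Z}$ is the Markov chain on $\{0,1\}$ with transition probabilities $p_{g_n}(j_{n-1},j_n)$. This chain exists and is unique, because
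\begin{equation}\label{e.mix}
|p_g(1,1)-p_g(0,1)|\le\frac{\al+\nu}{1+\al}<1 .
\end{equation}
We write $\la(t)$ for the resulting process. If $\la_n=+\infty$ for $n\le0$, then $(\la_1,\dots,\la_N)$ evolves autonomously and is the $N$-particle process of \cite{CP16}. The process started from \emph{step data}, where also $\la_n=0$ for $n\ge1$, is denoted by $\la^{\step}(t)$.

The \emph{reflected} process $\mu(t)$, with transition operator $\TR$, is defined by letting $(-\mu_{-n})_n$ evolve according to $\TT$. Its particles jump to the left and are updated in order of decreasing label.
\end{definition}

\begin{rem}\label{r.mono}
Start two particles from $(g,0)$, and put $p=\al/(1+\al)$. The second particle jumps with probability
\begin{equation}\label{e.jump}
p-p(1-p)(1-\nu)q^g .
\end{equation}
For $q<0$ this is larger for $g=1$ than for $g=2$. Hence no coupling preserves the order of configurations.
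\end{rem}

\subsection{Self duality}\label{s.dual}

In the rest of Section \ref{s.process} the parameters are admissible and $|\nu|<1$.

\begin{definition}[Duality functional]
Let $\la,\mu$ be configurations on the same finite or infinite interval of labels, with $\mu$ finite-valued and $\la\not\equiv+\infty$. Call them \emph{separated} if $\sum_n|q|^{\la_n-\mu_n}<\infty$, and in that case put
$$
\DD(\la,\mu)=\prod_n d(\la_n-\mu_n),\qquad d(s)=\frac{(\I\nu q^s;q)_\infty}{(\I q^s;q)_\infty},\qquad \langle\la,\mu\rangle=\min_n(\la_n-\mu_n).
$$
\end{definition}

The imaginary unit is what makes $\DD$ bounded for both signs of $q$.

\begin{lemma}\label{l.soft}
There is $c_0\in(0,\log\frac1{|q|})$ such that, for separated $\la,\mu$ and every label $n$,
\begin{equation}\label{e.soft}
|\DD(\la,\mu)|\le e^{-c_0(\mu_n-\la_n)_+},\qquad |1-\DD(\la,\mu)|\le C\sum_i\min\big(1,|q|^{\la_i-\mu_i}\big).
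\end{equation}
If $\Delta=\langle\la,\mu\rangle$, $\NN=\sum_n|q|^{\la_n-\mu_n-\Delta}$ and $|\theta|\le c_0/2$, then
\begin{equation}\label{e.shift}
\sum_{\ell\in\Z}e^{\theta\ell}\,\big|\DD(\la,\mu+\ell)-\one_{\ell\le\Delta}\big|\le Ce^{\theta\Delta}\NN^{C|\theta|}\log(2\NN).
\end{equation}
\end{lemma}

\begin{proof}
We have $|d(s)|^2=\prod_{k\ge s}(1+\nu^2q^{2k})/(1+q^{2k})$. Each factor is at most $1$, and those with $k\le0$ are at most $(1+\nu^2)/2$. Also $|1-d(s)|\le C\min(1,|q|^s)$. This gives \eqref{e.soft}. In \eqref{e.shift}, the absolute value is therefore at most $e^{-c_0i}$ for $\ell=\Delta+i$, $i\geq1$, and at most $\min(2,C\NN|q|^i)$ for $\ell=\Delta-i$, $i\geq0$. Summing over $i$ proves \eqref{e.shift}.
\end{proof}

\begin{theorem}\label{t.dual}
For separated $\la,\mu$,
$$\int\TT(\la,d\la')\,\DD(\la',\mu)=\int\TR(\mu,d\mu')\,\DD(\la,\mu').$$
\end{theorem}

\begin{proof}
First let the labels be $1,\dots,N$. Put $s_n=\la_n-\mu_n$. A jump of particle $n$ in either process multiplies $\DD$ by $\rho_n=(1-\I q^{s_n})/(1-\I\nu q^{s_n})$. So we must show that $\EE\prod_n\rho_n^{j_n}$ is the same for the two processes. Write $p_g=e_0f_0+q^ge_1f_1$, where
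$$
e_0=\binom11,\qquad e_1=\frac1{1+\al}\binom{\al}{-\nu},\qquad f_0=\frac{(1,\ \al)}{1+\al},\qquad f_1=(1,\ -1),
$$
and put $m_n(a,b)=f_a\,\mathrm{diag}(1,\rho_n)\,e_b$. The two expectations equal
$$
\sum_\sigma\prod_{n=1}^Nm_n(\sigma_{n-1},\sigma_n)\prod_{n=1}^{N-1}q^{\sigma_n(\la_n-\la_{n+1})}
\quad\text{and}\quad
\sum_\sigma\prod_{n=1}^Nm_n(\sigma_n,\sigma_{n-1})\prod_{n=1}^{N-1}q^{\sigma_n(\mu_n-\mu_{n+1})},
$$
where $\sigma_1,\dots,\sigma_{N-1}\in\{0,1\}$ and $\sigma_0=\sigma_N=0$. Now $m_n(1,0)=1-\rho_n$ and $m_n(0,1)=\al(1-\nu\rho_n)/(1+\al)^2$, while $1-\rho_n=\I q^{s_n}(1-\nu\rho_n)$. Hence $m_n(a,b)=(\gamma q^{s_n})^{a-b}m_n(b,a)$ with $\gamma=\I(1+\al)^2/\al$. Since
$$\prod_{n=1}^N(\gamma q^{s_n})^{\sigma_{n-1}-\sigma_n}=\prod_{n=1}^{N-1}q^{\sigma_n(s_{n+1}-s_n)},$$
the two sums agree term by term.

For infinitely many labels, apply this to those labels in $[-N,N]$ at which $\la$ is finite, and let $N\to\infty$. The jumps converge in law by \eqref{e.mix}, and the tails of the product $\DD$ tend to $1$ uniformly in the jumps.
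\end{proof}

The next result is our substitute for monotonicity.

\begin{corollary}\label{c.var}
For $N$-particle configurations $\la(0),\mu(0)$, every $t$, and every $1$-Lipschitz function $f$,
\begin{equation}\label{e.rev}
\big|\EE f\big(\langle\la(t),\mu(0)\rangle\big)-\EE f\big(\langle\la(0),\mu(t)\rangle\big)\big|\le C\log(2N),
\end{equation}
where $C$ depends only on $q,\nu$. In particular,
\begin{equation}\label{e.var}
\Big|\EE f\big(\la_N(t)\big)-\EE f\Big(\min_{1\le i\le N}\big(\la_i(0)+\la^{\step}_{N-i+1}(t)\big)\Big)\Big|\le C\log(2N).
\end{equation}
\end{corollary}

\begin{proof}
Theorem \ref{t.dual} gives $\EE\DD(\la(t),\mu(0)+\ell)=\EE\DD(\la(0),\mu(t)+\ell)$. By \eqref{e.shift} with $\theta=0$ and $\NN\le N$,
$$\sum_\ell\big|\PP\big(\langle\la(t),\mu(0)\rangle\ge\ell\big)-\PP\big(\langle\la(0),\mu(t)\rangle\ge\ell\big)\big|\le C\log(2N).$$
Summation by parts yields \eqref{e.rev}. Taking $\mu(0)\equiv0$ yields \eqref{e.var}.
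\end{proof}

\subsection{Eigenfunctions}\label{s.eigen}

Put $\fm(g)=(\nu;q)_g/(q;q)_g>0$. For $z\in(0,1)$ the $q$-binomial theorem gives
$$
\sum_{g\ge0}\fm(g)z^g=e^{\Phi(z)},\qquad \Phi(z)=\log\frac{(\nu z;q)_\infty}{(z;q)_\infty}=\sum_{i\ge1}\frac{1-\nu^i}{1-q^i}\,\frac{z^i}i .
$$
A gap has \emph{fugacity} $z$ if its law is $\fm(g)z^ge^{-\Phi(z)}$. Its mean is positive and strictly increasing in $z$.

\begin{definition}[Two-sided walks]
For $z,w\in(0,1)$, let $\pi_{z,w}$ be the $\sigma$-finite measure on finite-valued configurations with the consistent marginals
\begin{equation}\label{e.pi}
\pi_{z,w}(\mu_a,\dots,\mu_b)=\frac{w^{\mu_a}e^{a\Phi(w)}}{z^{\mu_b}e^{b\Phi(z)}}\prod_{n=a+1}^b\fm(\mu_{n-1}-\mu_n),\qquad a\le b.
\end{equation}
Thus for \emph{every} label $n$, given $\mu_n$, the gaps are independent. Those with labels at most $n$ have fugacity $w$, and the others have fugacity $z$.
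\end{definition}

\begin{lemma}\label{l.adj}
We have $(1+\al w)\,\pi_{z,w}(d\mu)\,\TT(\mu,d\mu')=(1+\al z)\,\pi_{z,w}(d\mu')\,\TR(\mu',d\mu)$.
\end{lemma}

\begin{proof}
We compare marginals on $[a,b]$, writing $\mu'=\mu+j$. A gap of fugacity $w$ has $\EE q^g=(1-w)/(1-\nu w)$, so $\EE p_g(0,1)=\al w\,\EE p_g(1,0)$. Hence on the left-hand side $j_a$ is independent of $\mu_a,\dots,\mu_b$ and has law $(\al w)^{j_a}/(1+\al w)$. Likewise, on the right-hand side $j_b$ has law $(\al z)^{j_b}/(1+\al z)$. After cancelling common factors in \eqref{e.pi}, the claim becomes
$$\al^{j_a}\prod_{n=a+1}^b\fm(g_n)p_{g_n}(j_{n-1},j_n)=\al^{j_b}\prod_{n=a+1}^b\fm(g'_n)p_{g'_n}(j_n,j_{n-1}).$$
This follows from the identity $\al^j\fm(g)p_g(j,j')=\al^{j'}\fm(g')p_{g'}(j',j)$ for $g'=g+j-j'$, which amounts to $\fm(g+1)(1-q^{g+1})=\fm(g)(1-\nu q^g)$.
\end{proof}

Call $\la$ \emph{step-like} if $\la_n=+\infty$ for all small $n$ and $\la_n$ is a finite constant for all large $n$. The dynamics preserves this property, since $p_0(0,1)=0$ and $p_0(1,1)<1$.

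\begin{proposition}\label{p.eigen}
Let $\la$ be step-like. For $0<z_1<\dots<z_k<w_k<\dots<w_1<1$ with $w_1/z_1<e^{c_0/k}$, put
\begin{equation}\label{e.xi}
\Xi(\la)=\int\prod_{i=1}^k\DD(\mu^{i-1},\mu^i)\,\pi_{z_i,w_i}(d\mu^i),\qquad\mu^0=\la.
\end{equation}
For $k=1$ and $0<w_1<z_1<1$ with $z_1/w_1<e^{c_0}$, put instead
\begin{equation}\label{e.xiplus}
\Xi(\la)=\int\big(1-\DD(\la,\mu)\big)\,\pi_{z_1,w_1}(d\mu).
\end{equation}
In both cases the integral converges absolutely, and
$$\TT\,\Xi=\prod_{i=1}^k\frac{1+\al w_i}{1+\al z_i}\ \Xi .$$
\end{proposition}

\begin{proof}
By the law of large numbers and the ordering of the fugacities, $\mu^{i-1}$ and $\mu^i$ are almost everywhere separated. Fix $n$ with $\la_n<\infty$. By \eqref{e.soft}, the modulus of the integrand in \eqref{e.xi} is at most $e^{-c_0(\mu^i_n-\la_n)_+}$ for each $i$. Therefore
\begin{equation}\label{e.dom}
\prod_{i=1}^k|\DD(\mu^{i-1},\mu^i)|\le\prod_{i=1}^ke^{-(c_0/k)(\mu^i_n-\la_n)_+},
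\end{equation}
and the right-hand side is integrable. Similarly, the integral of $|1-\DD|$ in \eqref{e.xiplus} is at most a constant times $\sum_n(w_1/z_1)^{\la_n}e^{n(\Phi(w_1)-\Phi(z_1))}<\infty$.

A time step changes each coordinate by at most one, so these bounds also justify Fubini's theorem in what follows. Let $f(\mu^1)$ be the integral over $\mu^2,\dots,\mu^k$ in \eqref{e.xi}. By Theorem \ref{t.dual} and then Lemma \ref{l.adj},
$$
\TT\,\Xi(\la)=\int\pi_{z_1,w_1}(d\mu')\TR(\mu',d\mu)\,\DD(\la,\mu)f(\mu')
=\frac{1+\al w_1}{1+\al z_1}\int\pi_{z_1,w_1}(d\mu)\,\DD(\la,\mu)\,\TT f(\mu).
$$
Repeating this for $\TT f$, and so on, we end with $\TT1=1$. The same computation with $f=1$ and with $1-\DD$ in place of $\DD$ handles \eqref{e.xiplus}.
\end{proof}

\section{$e_q$-Laplace transform formula for arbitrary initial data}\label{s.laplace}

In this section the first particle has label $1$, and the $s$-th time step uses a parameter $\al_s$. We assume only that each $(q,\nu,\al_s)$ is admissible. The $J$ higher spin process of \cite{CP16} is the case in which the $\al_s$ run periodically through $\al,q\al,\dots,q^{J-1}\al$.

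Let $\mathcal C$ be a circle centered on the real axis which encloses $0$, $\nu$ and $q\mathcal C$, and has $1$ in its exterior. For example, it may cross the real axis just below $\min(0,\nu,q)$ and just below $1$. Let $C_1$ be a sufficiently small circle around $1$. Both are positively oriented, and Fredholm determinants on $C_1$ are taken with respect to $dw/2\pi\I$.

For $\vec u\in\mathcal C^m$ and $w,w'\in C_1$ define
\begin{equation}\label{e.kernel}
K^{\vec u}_\zeta(w,w')=\sum_{k\ge1}\zeta^k\,\frac{\sg(w)}{\sg(q^kw)}\,\frac1{q^kw-w'},\qquad
\sg(w)=\frac{(\nu w;q)^{n-1}_\infty}{(w;q)^n_\infty}\prod_{s=1}^t\frac1{1+\al_sw}\prod_{j=1}^m\frac1{1-u_jw}.
\end{equation}
The series converges for $|\zeta|<1$. Subtracting Taylor polynomials at $z=0$ of $1/(\sg(z)(z-w'))$ continues it analytically to $\zeta\notin\{1,q^{-1},q^{-2},\dots\}$.

\begin{theorem}\label{t.fred}
Start the process from any $\la_1(0)\ge\dots\ge\la_n(0)$. Put $m=\la_1(0)-\la_n(0)$, and for $1\le j\le m$ put $\eta_j=\#\{1\le i\le n:\la_i(0)\ge\la_n(0)+j\}$. Then for all $t\ge0$ and $\zeta\notin\{1,q^{-1},q^{-2},\dots\}$,
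$$
\EE\bigg[\frac1{(\zeta q^{x_n(t)-x_n(0)};q)_\infty}\bigg]
=\oint_{\mathcal C}\!\cdots\!\oint_{\mathcal C}\det\big(I+K_\zeta^{\vec u}\big)_{L^2(C_1)}
\prod_{1\le A<B\le m}\frac{u_A-u_B}{u_A-qu_B}\prod_{j=1}^m\Big(\frac{1-u_j}{\nu-u_j}\Big)^{\eta_j}\frac{du_j}{2\pi\I\,u_j}.
$$
\end{theorem}

\begin{proof}
By translation invariance we may assume $\la_n(0)=0$. Write $\omega(d\vec u)$ for the measure against which the determinant is integrated. We will show that, on $n$-particle configurations,
\begin{equation}\label{e.mixture}
\delta_{\la(0)}=\oint\omega(d\vec u)\ \delta_{\step}\,\TT_{-u_1}\cdots\TT_{-u_m}.
\end{equation}
Here $\TT_{-u}$ is defined by the same rational weights as before, which are now complex.

Let us first see that this suffices. For $m=0$, $q,\nu\in(0,1)$ and $\al_s>0$, the theorem is \cite[Theorem 4.2 and Section 5.7]{CP16}, with the Mellin--Barnes integral evaluated by residues. Fix $|\zeta|<1$. The left-hand side is then a finite sum, and the determinant does not depend on the radius of $C_1$ once that is small. So both sides are analytic in $\al_s\in\CC\setminus\{-1\}$, and real analytic on the connected set $\{(q,\nu):|q|<1,\ \nu<1,\ q\nu<1\}$. Hence the step formula holds for all such parameters.\footnote{Analytic continuation was suggested for this purpose in \cite[Section 5.1]{CP16}.} Apply it with the parameters $-u_1,\dots,-u_m,\al_1,\dots,\al_t$, integrate against $\omega$, and use \eqref{e.mixture}. Continuation in $\zeta$ gives the theorem.

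To prove \eqref{e.mixture}, consider the vertex model with $m$ rows and with columns $0,1,2,\dots$. The vertex in column $i$ and row $j$ has the weights $p_g$ with parameters $(q,\nu_i,-u_j)$. One arrow enters each row from the left, and none enter from below. Let $P_{\vec u}(\kappa)$ be the total weight of the configurations whose arrows exit at the top in columns $\kappa_1\ge\dots\ge\kappa_m\ge0$. In this stochastic normalization, the spatial orthogonality theorem of \cite[Section 7]{BP18} states that, for $q\in(0,1)$ and $\nu_i\in(0,1)$ close to one another,
\begin{equation}\label{e.orth}
\oint\!\cdots\!\oint P_{\vec u}(\kappa)\prod_{A<B}\frac{u_A-u_B}{u_A-qu_B}\prod_{j=1}^m\bigg(\frac1{u_j-\nu_{\eta_j}}\prod_{i=0}^{\eta_j-1}\frac{1-u_j}{\nu_i-u_j}\bigg)\frac{du_j}{2\pi\I}=\one_{\kappa=\eta}.
\end{equation}
The $u_A$ contour encloses all $\nu_i$ and $q$ times the $u_B$ contour for $B>A$, but not $1$. Starting with $u_1$, we may deform all contours to one circle $|u|=R$ with $\sup\nu_i<R<1$. Then \eqref{e.orth} extends analytically to $\nu_0=0$ and $\nu_1=\nu_2=\dots=\nu\in(0,R)$. For these values it reads $\oint\omega(d\vec u)P_{\vec u}(\kappa)=\one_{\kappa=\eta}$.

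When $\nu_0=0$, an arrow passes column $0$ with weight $\al/(1+\al)$, where $\al=-u_j$, whatever the occupation of that column. This is the jump weight of the first particle. Hence $P_{\vec u}$ is the measure $\delta_{\step}\TT_{-u_1}\cdots\TT_{-u_m}$, under the correspondence $\la_i=\#\{j:\kappa_j\ge i\}$.

Take $R<(1+\nu)/2$. The only weight other than $1$ which can occur an unbounded number of times is $(\nu-u_j)/(1-u_j)$, and its modulus is now less than $1$. We may therefore sum over $\la_{n+1},\la_{n+2},\dots$ under the integral. This proves \eqref{e.mixture} for $q,\nu\in(0,1)$. Its right-hand side is real analytic in $(q,\nu)$ on the connected set above, so it holds in general.
\end{proof}

\begin{rem}
Identity \eqref{e.mixture} applies to any observable. For instance, it carries the joint moment formula of \cite[Theorem 4.1]{CP16} over to arbitrary initial data.
\end{rem}

Half-stationary data enters the step formula only through a change of the function $\sg$. One might hope for the same in general. This fails already for two particles, even if the coefficients in \eqref{e.kernel} may be changed freely.

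\begin{proposition}\label{p.nogo}
Let $n=2$ and $\la(0)=(g,0)$ with $g\ge1$. For all but at most three values of $\zeta$, there are no continuous functions $A_k$ on $C_1$, with $\sum_k\sup|A_k|<\infty$, such that for all $t$ and all admissible $\al_s$ the expectation in Theorem \ref{t.fred} is the Fredholm determinant of the kernel
$$\sum_{k\ge1}\frac{A_k(w)}{q^kw-w'}\prod_{s=1}^t\frac{1+\al_sq^kw}{1+\al_sw}.$$
\end{proposition}

\begin{proof}
Fix distinct admissible $\al_1,\al_2,\al_3$, and let $\tau_S$ be the expectation after the steps $\al_s$, $s\in S$. Soliton determinants $\det\big[\delta_{ij}+\frac{a_i}{z_i-w_j}\prod_{s\in S}\frac{1+\al_sz_i}{1+\al_sw_i}\big]$ satisfy the Hirota--Miwa equation \cite{Miw82}
$$\sum_{\mathrm{cyclic}}(\al_1-\al_2)\,\al_3\,\tau_{12}\,\tau_3=0.$$
Fredholm determinants of the stated form are limits of such determinants by Riemann sums, so they satisfy it too.

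On the other hand, $(\zeta;q)_\infty\tau_S=\EE(\zeta;q)_{\la_2}$. Thus $(\zeta;q)_\infty^2$ times the cyclic sum is a polynomial in $\zeta$ of degree at most three. Its cubic coefficient is $-q\sum_{\mathrm{cyclic}}(\al_1-\al_2)\al_3P_{12}P_3$, where $P_S$ is the probability that the second particle jumps at every step. Put $v_s=\al_s/(1+\al_s)^2$. By \eqref{e.jump},
$$P_s=v_s\big(1+\al_s-(1-\nu)q^g\big),\qquad P_{12}=P_1P_2-b\,v_1v_2,\qquad b=(1-q^g)(1-\nu)(1-q)q^{g-1}.$$
The cubic coefficient is therefore $qb\,v_1v_2v_3\sum_{\mathrm{cyclic}}(\al_1-\al_2)\al_3^2$, which is not zero.
\end{proof}

\section{Convergence to the KPZ fixed point}\label{s.asym}

Throughout this section $(q,\nu,\al)$ is admissible, $|\nu|<1$, and $\al$ does not depend on time.

\subsection{Scaling and statement}

\begin{definition}[Rescaled height function]
Fix a fugacity $r\in(0,1)$, and put
$$
\phi_k=(z\partial_z)^k\Phi(z)\big|_{z=r},\qquad\psi_k=(z\partial_z)^k\log(1+\al z)\big|_{z=r},\qquad\Gamma=\frac{\psi_2}2\Big(\frac{\phi_3}{\phi_2}-\frac{\psi_3}{\psi_2}\Big).
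$$
The series for $\Phi$ gives $\phi_3\geq\phi_2>0$. Also $\psi_2>0$ and $\psi_3/\psi_2=1-2\psi_1<1$, so $\Gamma>0$. For $\e>0$, attach to a time $t$, a label $n$ and a value $\ell$ the coordinates
$$
\st=\Gamma\e^3t,\qquad\sx=\tfrac12\e^2(n\phi_2-t\psi_2),\qquad\su=\e(t\psi_1-n\phi_1-\ell).
$$
Put $h^\e_t(\sx)=\e\big(t\psi_1-n\phi_1-\la_n(t)\big)$ at these \emph{lattice points} $\sx$, and $h^\e_t=-\infty$ elsewhere.
\end{definition}

The mean gap $\phi_1$ takes every value in $(0,\infty)$ as $r$ varies. We write $h^\e\to h$ for convergence of hypographs. This means that $\limsup h^\e(\sx^\e)\le h(\sx)$ whenever $\sx^\e\to\sx$, and that $h^\e(\sx^\e)\to h(\sx)$ for some such sequence. In this topology the upper semicontinuous functions $\R\to[-\infty,\infty]$ form a compact metrizable space. Let $\fh_s(\cdot\,;h)$ be the KPZ fixed point started from $h$. Its multipoint distributions are the Fredholm determinants \eqref{e.mqr}.

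\begin{theorem}\label{t.kpz}
Take deterministic initial configurations such that $h_0^\e\to h_0\not\equiv-\infty$ as $\e\to0$, and $h_0^\e(\sx)\le L(1+|\sx|)$ for some fixed $L$. Let $\Gamma\e^3t_\e\to\sT>0$, and let $\sx_i^\e\to\sx_i$ be lattice points at time $t_\e$, where $\sx_1<\dots<\sx_p$. Then
$$\big(h^\e_{t_\e}(\sx^\e_i)\big)_{i=1}^p\ \longrightarrow\ \big(\fh_\sT(\sx_i;h_0)\big)_{i=1}^p\qquad\text{in law}.$$
\end{theorem}

We first treat \emph{$L$-localized} initial data. By this we mean that $\la_n(0)=+\infty$ for $\e^2n<-L$, that $\la_n(0)$ is a finite constant for $\e^2n\ge L$, and that $|\max h_0^\e|\le L$.

For real $\sz,\sw$, put $z=re^{\e\sz}$, $w=re^{\e\sw}$ and
$$\pi^{\e,t}_{\sz,\sw}=\e\Big(\frac{1+\al z}{1+\al w}\Big)^t\pi_{z,w}.$$
Let $\MM^\e_t$ be $\Xi(\la(t))$ with each $\pi_{z_i,w_i}$ replaced by $\pi^{\e,t}_{\sz_i,\sw_i}$. By Proposition \ref{p.eigen}, $\MM^\e_t$ is a martingale when $\e$ is small. Taylor expansion in \eqref{e.pi} gives, for fixed $\sz,\sw$,
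\begin{equation}\label{e.weight}
\pi^{\e,t}_{\sz,\sw}(\mu_n=\ell)=\e\exp\Big((\sz-\sw)\su-(\sz^2-\sw^2)\sx-\tfrac13(\sz^3-\sw^3)\st+O\big(\e|\sx|+\e\st\big)\Big).
\end{equation}
Now rescale $\mu$ in the same way as $\la(t)$, interpolate linearly, and subtract the value at the lattice point nearest to $0$. The result is a two-sided random walk $\bar B^\e$, whose exponential moments on compact sets are bounded uniformly in $\e$. It converges in law to a Brownian motion with diffusion coefficient $2$, with slope $2\sz$ on $\R_+$ and slope $2\sw$ on $\R_-$. By Donsker's theorem and a maximal inequality, the convergence holds in the norm $\sup|f(\sx)|/(1+|\sx|)$.

\subsection{A priori bounds}

\begin{lemma}\label{l.apriori}
Fix $L$, $\sT$ and a compact set of values of $r$. There are $C$ and $\e_j>0$, $j\in\Z_{\ge1}$, with the following property. For $L$-localized data, $m\ge0$ and $\e<\e_j$, each of these events has probability at least $1-e^{-m}$:
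\begin{enumerate}
\item[(a)] $h_t^\e(\sx)\le m+Cj^2-j|\sx|$ for all $\sx$ and all $\st\le\sT$;
\item[(b)] for every $\st\le\sT$ there is $\sx$ with $|\sx|\le C(m+1)$ and $h_t^\e(\sx)\ge-C(m+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $k=1$ and $|\sz-\sw|=1$. Put $Y_t=\pi^{\e,t}_{\sz,\sw}(\mu\le\la(t))$ if $\sz<\sw$, and $Y_t=\pi^{\e,t}_{\sz,\sw}(\mu\not\le\la(t))$ if $\sz>\sw$. We claim that, for small $\e$ and for every trajectory,
\begin{equation}\label{e.compare}
|\MM_t^\e-Y_t|\le\tfrac12Y_t,\qquad\st\le\sT.
\end{equation}

Let $n_0=\lceil L\e^{-2}\rceil$, and write $\mu=\bar\mu+\ell$ with $\bar\mu_{n_0}=0$. The weight of $\ell$ is proportional to $e^{\theta\ell}$, where $\theta=\e(\sw-\sz)$. Let $\Delta$ and $\NN$ be as in Lemma \ref{l.soft} for the pair $\la(t),\bar\mu$. Then \eqref{e.shift} gives
$$
\frac{|\MM^\e_t-Y_t|}{Y_t}\le C\e\,\frac{\EE_{\bar\mu}\big[e^{\theta\Delta}\NN^{C\e}\log(2\NN)\big]}{\EE_{\bar\mu}\big[e^{\theta\Delta}\big]}.
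$$
The event $\NN\le\e^{-4}$ contributes $O(\e\log\frac1\e)$. For its complement, note that $\la_n(t)\ge\la_{n_0}(t)-t$ for all $n\ge n_0$. Hence $\Delta$ is within $t$ of $\Delta_0=\min_{n\le n_0}(\la_n(t)-\bar\mu_n)$, and
$$\NN\le\NN':=C\e^{-2}+\sum_{n>n_0}\min\big(1,|q|^{-\bar\mu_n-t}\big).$$
The variable $\NN'$ is independent of $\Delta_0$. Since $-\bar\mu_n$ has positive drift and $t\le C\e^{-3}$, we have $\PP(\NN'>s)\le Ce^{-cs}$ for $s\ge\e^{-4}$. So the complement contributes at most $Ce^{2\e t-c\e^{-4}}$, and \eqref{e.compare} follows.

Thus $\operatorname{Re}\MM^\e_t$ is a nonnegative martingale, and Doob's inequality gives
\begin{equation}\label{e.doob}
\PP\Big(\max_{\st\le\sT}Y_t>3e^mY_0\Big)\le e^{-m}.
\end{equation}
By \eqref{e.weight}, $Y_t$ is within a constant factor of
\begin{equation}\label{e.Y}
e^{-(\sz^3-\sw^3)\st/3}\ \EE_{\bar B^\e}\exp\big((\sz-\sw)\max(h_t^\e-\bar B^\e)\big).
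\end{equation}
At $t=0$ the maximum is attained at a label with $|n|\le n_0$. Hence $Y_0\le e^{C(1+|\sz|)}$ for small $\e$.

For (a), take $(\sz,\sw)=(j+1,j)$. If $\sx\le0$ is the lattice point with label $n$, then \eqref{e.weight} gives
$$Y_t\ge\pi^{\e,t}_{\sz,\sw}\big(\mu_n>\la_n(t)\big)\ge\exp\big(h_t^\e(\sx)+j|\sx|-Cj^2\big).$$
For $\sx\ge0$ the same holds with $(\sz,\sw)=(-j,-j-1)$. Now apply \eqref{e.doob}.

For (b), take $(\sz,\sw)=(0,1)$. With probability at least $\frac12$ we have $\bar B^\e(\sx)\ge-C-3|\sx|$ for all $\sx$. So \eqref{e.Y} gives $Y_t\ge c\exp\big(-\max_\sx(h^\e_t(\sx)+3|\sx|)\big)$. By \eqref{e.doob}, outside an event of probability $\frac12e^{-m}$ there is at each time a point with $h_t^\e(\sx)+3|\sx|\ge-m-C$. By (a) with $j=4$, outside another such event this point has $|\sx|\le2m+C$.
\end{proof}

\subsection{Convergence of hypographs}

Choose $j_\e\to\infty$ so slowly that $\e<\e_j$ for all $j\le j_\e$. Let $\UU_M$ be the set of upper semicontinuous functions $h$ such that
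\begin{equation}\label{e.class}
\max h\ge-M\qquad\text{and}\qquad h(\sx)\le Mj^2-j|\sx|\quad\text{for all }\sx\in\R,\ j\in\Z_{\ge1}.
\end{equation}
Define $\UU^\e_M$ in the same way, but using only $j\le j_\e$. A function in either set attains its maximum in $[-2M,2M]$. Limits of functions in $\UU_M^\e$ lie in $\UU_M$. For $h\in\UU_M$, let $\chi_h(z,w)$ be the scattering function defined in \eqref{e.chi}.

\begin{lemma}\label{l.limit}
Fix $\sz_1<\dots<\sz_k<\sw_k<\dots<\sw_1$. Over step-like configurations with $h^\e_t\in\UU_M^\e$, and for bounded $\st$, the quantity $\MM_t^\e$ is bounded uniformly in small $\e$. If along a sequence of such configurations $h^\e_t\to h$ and $\st\to\sigma$, then
$$\MM^\e_t\ \longrightarrow\ e^{-\sigma\sum_i(\sz_i^3-\sw_i^3)/3}\,\det\big[\chi_h(\sz_i,\sw_j)\big]_{i,j=1}^k .$$
\end{lemma}

\begin{proof}
Write the rescaled $\mu^i$ as $B_i^\e=u_i+\bar B^\e_i$. By \eqref{e.weight}, $\MM^\e_t$ equals $e^{-\st\sum_i(\sz_i^3-\sw_i^3)/3+o(1)}$ times a Riemann sum, over $u\in\R^k$, of
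$$\prod_ie^{(\sz_i-\sw_i)u_i}\ \EE\prod_i\DD(\mu^{i-1},\mu^i).$$
Apply \eqref{e.dom} at a maximizer of $h_t^\e$. For any fixed $A>0$ and small $\e$, it bounds the expectation by $C\prod_i\min(1,e^{Au_i})$. Taking $A>\sw_1-\sz_1$ proves boundedness, and allows us to take the limit separately for each $u$.

Realize the convergence $B^\e_i\to B_i$ almost surely in the weighted norm. By \eqref{e.class} and the ordering of the slopes, the $k$ numbers $\min(B_1^\e-h_t^\e)$ and $\min(B^\e_i-B^\e_{i-1})$ converge to $\min(B_1-h)$ and $\min(B_i-B_{i-1})$. For almost every $u$ these limits are almost surely nonzero.

If one of the limits is negative, the corresponding factor $\DD$ tends to $0$ by \eqref{e.soft}. If all are positive, then for some $\delta>0$ all the differences are eventually at least $\delta(1+|\sx|)$. In that case \eqref{e.soft} shows that each factor satisfies $|1-\DD|\le C\sum_n|q|^{\delta(1+|\sx|)/\e}\to0$. The Riemann sums therefore converge to
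$$\int_{\R^k}\prod_ie^{(\sz_i-\sw_i)u_i}\ \PP(h<B_1<\dots<B_k)\,du,$$
which equals the determinant by Lemma \ref{l.chi}.
\end{proof}

\begin{proposition}\label{p.hypo}
Take $L$-localized data with $h_0^\e\to h_0$, and let $\Gamma\e^3t_\e\to\sT>0$. Then $h^\e_{t_\e}\to\fh_\sT(\cdot\,;h_0)$ in law.
\end{proposition}

\begin{proof}
Let $\sigma_\e$ be the minimum of $t_\e$ and the first time at which $h^\e_t\notin\UU_M^\e$. Use Lemma \ref{l.apriori} up to time $\sT+1$, with $m=(M-C)j^2$ in (a) and $m=M/C-1$ in (b). It shows that $\PP(\sigma_\e<t_\e)\to0$ as $M\to\infty$, uniformly in small $\e$. For large $M$ we have $h^\e_0\in\UU^\e_M$. One step moves each point of the graph by $O(\e)$, so $h^\e_{\sigma_\e}\in\UU^\e_{M+1}$.

Let $h$ be a subsequential limit in law of $h^\e_{t_\e}$. Along a further subsequence, the triple $(h^\e_{t_\e},\Gamma\e^3\sigma_\e,h^\e_{\sigma_\e})$ converges in law to some $(h,\sigma,h')$. Optional stopping gives $\EE\MM^\e_{\sigma_\e}=\MM^\e_0$. By Lemma \ref{l.limit}, the pair $(\sigma,h')$ therefore satisfies the hypothesis of Proposition \ref{p.unique}. With $F_s$ as in \eqref{e.mqr}, we obtain
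$$\EE F_{s+\sT-\sigma}(h')=F_{s+\sT}(h_0),\qquad s>0.$$
The probability that $(\sigma,h')=(\sT,h)$ tends to $1$ as $M\to\infty$, and $0\le F_s\le1$. Hence $h\in\bigcup_M\UU_M$ almost surely, and $\EE F_s(h)=F_{s+\sT}(h_0)$. In other words, $\fh_s(\cdot\,;h)$ has the same law as $\fh_{s+\sT}(\cdot\,;h_0)$. Let $s\downarrow0$ and use fact (F1) of Appendix \ref{s.fp}.
\end{proof}

\subsection{Convergence at individual points}

Convergence of hypographs does not exclude narrow downward spikes. To rule them out we use the limit shape
\begin{equation}\label{e.shape}
\XX(n,t)=\sup_{0<r<1}\big(t\psi_1(r)-n\phi_1(r)\big).
\end{equation}
Since $\Gamma>0$, the ratio $\psi_2/\phi_2$ has negative derivative in $r$. It decreases from $v_*=\al(1-q)/(1-\nu)$ to $0$. So for $0<n/t<v_*$ the function $\XX$ is smooth, and the supremum is attained where $\psi_2/\phi_2=n/t$. For $r$ and $n/t$ in compact subsets of $(0,1)$ and $(0,v_*)$, Taylor's theorem gives
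\begin{equation}\label{e.taylor}
\XX(n,t)\le t\psi_1-n\phi_1+C(n\phi_2-t\psi_2)^2/t.
\end{equation}

\begin{lemma}\label{l.step}
For $n/t$ in a compact subset of $(0,v_*)$, we have $E(n,t):=\EE\big(\la_n^{\step}(t)-\XX(n,t)\big)_+\le Ct^{1/3}$.
\end{lemma}

\begin{proof}
Since $\la^{\step}_n(t)\le t$ and $\XX\ge0$, we have $E(n,t)\le t$. So we may assume that $t$ is large. Choose $r$ with $\psi_2/\phi_2=n/t$, and put $t_1=\lfloor t/2\rfloor$ and $t_2=t-t_1$. Apply Lemma \ref{l.apriori}(b) with $\e=t^{-1/3}$. It provides a label $n_*$ and a variable $V\ge1$ with uniformly exponential tails, both determined at time $t_1$, such that
$$|n_*-nt_1/t|\le Vt^{2/3},\qquad\la^{\step}_{n_*}(t_1)\le t_1\psi_1-n_*\phi_1+Vt^{1/3}.$$
The event $V>t^{1/6}$ contributes $o(1)$ to $E(n,t)$. Off this event, $n'=n-n_*+1$ satisfies $|n'/t_2-n/t|\le Ct^{-1/6}$, and \eqref{e.taylor} gives
$$\la^{\step}_{n_*}(t_1)+\XX(n',t_2)\le\XX(n,t)+CV^2t^{1/3}.$$
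Condition on the configuration at time $t_1$, apply \eqref{e.var}, and bound the minimum by its term $i=n_*$. This yields
$$E(n,t)\le Ct^{1/3}+\max\big\{E(n',t_2):|n'/t_2-n/t|\le Ct^{-1/6}\big\}.$$
Iterate until the time falls below $t^{1/3}$, and then use the trivial bound. The ratio $n/t$ changes by $o(1)$ in total, so the constants stay uniform. The errors form a geometric series.
\end{proof}

\begin{proposition}\label{p.point}
In the setting of Proposition \ref{p.hypo}, take countably many sequences of lattice points $\sx^\e\to\sx$. Then $h^\e_{t_\e}(\sx^\e)\to\fh_\sT(\sx;h_0)$ in law, jointly for all these sequences and with the convergence of hypographs.
\end{proposition}

\begin{proof}
Pass to a joint subsequential limit. Consider one sequence $\sx^\e\to\sx$, and let $Z\in[-\infty,\infty]$ be the limit of $h^\e_{t_\e}(\sx^\e)$. Convergence of hypographs gives $Z\le\fh_\sT(\sx;h_0)$. To obtain equality, it is enough to show that $Z$ stochastically dominates $\fh_\sT(\sx;h_0)$.

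Fix $0<\delta<\sT$, and put $t'=\lfloor\delta/(\Gamma\e^3)\rfloor$. Let $Z^\e_\delta$ be the maximum of $h^\e_{t_\e-t'}$ over the open interval of radius $\delta^{2/3}$ around $\sx$, attained at the label $n_*$. If $n$ is the label of $\sx^\e$, then $n'=n-n_*+1$ satisfies $|n'\phi_2-t'\psi_2|\le C(t')^{2/3}$. Apply \eqref{e.var} from time $t_\e-t'$, keeping the term $i=n_*$. By Lemma \ref{l.step} and \eqref{e.taylor},
$$\EE\big(Z^\e_\delta-h^\e_{t_\e}(\sx^\e)\big)_+\le C\delta^{1/3}+o(1).$$
Proposition \ref{p.hypo} gives $\liminf_\e\PP(Z_\delta^\e>a)\ge\PP(\fh_{\sT-\delta}(\sx;h_0)>a)$ for every $a$. Letting $\delta\to0$ and using (F1) proves the domination.
\end{proof}

\subsection{General initial data}

\begin{proof}[Proof of Theorem \ref{t.kpz}]
We may assume that $\la_n(0)=+\infty$ for $n<-\e^{-4}$. Indeed, by \eqref{e.mix} the original and the modified process can be coupled so that the largest label at which they differ increases, at each step, by at most an independent geometric variable. With probability tending to one, it is still negative at time $t=t_\e$.

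Fix real $a_1,\dots,a_p$, and let $n_i$ be the label of $\sx^\e_i$. Put $\ell_i=\lfloor t\psi_1-n_i\phi_1-a_i/\e\rfloor$, and $\mu_n(0)=\max\{\ell_i:n_i\ge n\}$ for $n\le n_p$. Since $\la(t)$ is nonincreasing,
\begin{equation}\label{e.left}
-\e\langle\la(t),\mu(0)\rangle=\max_i\big(h^\e_t(\sx_i^\e)-a_i\big)+O(\e).
\end{equation}
Put $n_0=\lfloor t\psi_2/\phi_2\rfloor$ and $\ell_0=\lfloor t\psi_1-n_0\phi_1\rfloor$. Then $\tilde\la_n(\cdot)=\ell_0-\mu_{n_0-n}(\cdot)$ is an exclusion process with localized data. Its rescaled initial height converges to the function $\tilde h_0$ which equals $-a_i$ at $-\sx_i$ and $-\infty$ elsewhere. After shifting its lattice by $O(\e^2)$, we have
\begin{equation}\label{e.right}
-\e\langle\la(0),\mu(t)\rangle=\max_\sx\big(h_0^\e(\sx)+\tilde h^\e_t(-\sx)\big)+O(\e).
\end{equation}

We claim that \eqref{e.right} converges in law to $\sup_\sx\big(h_0(\sx)+\fh_\sT(-\sx;\tilde h_0)\big)$. Choose countably many points $\sy$ such that the pairs $(\sy,h_0(\sy))$ are dense in the finite part of the graph of $h_0$. For each, choose lattice points $\sy^\e\to\sy$ with $h_0^\e(\sy^\e)\to h_0(\sy)$. Apply Proposition \ref{p.point} to $\tilde h^\e_t$ at the points $-\sy^\e$, and realize the convergence almost surely. The lower bound follows from the continuity of $\fh_\sT$. For the upper bound, Lemma \ref{l.apriori}(a) with $j\geq L+1$ confines the maximizer to a compact set with high probability. On a compact set the bound follows from convergence of hypographs.

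By fact (F2), the limit has the law of $\max_i(\fh_\sT(\sx_i;h_0)-a_i)$. Only $O(\e^{-4})$ particles are involved, so \eqref{e.rev} shows that \eqref{e.left} has the same limit in law. As the $a_i$ are arbitrary, the theorem follows.
\end{proof}

\section{Specializations and the remaining case}\label{s.spec}

In Sections \ref{s.tw} and \ref{s.hydro} the parameters are as in Section \ref{s.asym}, so $q$ may be negative.

\subsection{Step and flat initial data}\label{s.tw}

Step data converges to a narrow wedge for every $r$. So Theorem \ref{t.kpz} gives the Airy$_2$ process throughout the rarefaction fan $0<n/t<v_*$. In particular, for $n=\lfloor t\psi_2/\phi_2\rfloor$,
\begin{equation}\label{e.tw}
\lim_{t\to\infty}\PP\bigg(\frac{\XX(n,t)-\la_n^{\step}(t)}{(\Gamma t)^{1/3}}\le a\bigg)=F_{\mathrm{GUE}}(a).
\end{equation}
The flat data $\la_n(0)=-\lfloor n\phi_1\rfloor$ converges to $h_0\equiv0$. It gives the Airy$_1$ process at every density.

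\subsection{Hydrodynamic limit}\label{s.hydro}

The process follows the Hopf--Lax formula, including after shocks have formed.

\begin{corollary}
Uniformly over $n$ and over all $n$-particle initial configurations, as $t\to\infty$,
$$\EE\Big|\la_n(t)-\min_{1\le i\le n}\big(\la_i(0)+\XX(n-i+1,t)\big)\Big|\le o(t)+C\log(2n).$$
\end{corollary}

\begin{proof}
The function $\XX(\cdot,1)$ is continuous and nonincreasing. It equals $\al/(1+\al)$ at $0$, which is the speed of the first particle, and it vanishes on $[v_*,\infty)$. Also $\la_n^{\step}(t)$ is nonincreasing in $n$ and lies in $[0,t]$. Hence \eqref{e.tw} implies $\EE\sup_{n\geq1}|\la_n^{\step}(t)-\XX(n,t)|=o(t)$. Now apply \eqref{e.var}.
\end{proof}

\subsection{The case $\nu\le-1$}

Admissible parameters with $\nu\le-1$ exist when $\al\ge1$, and Theorem \ref{t.fred} covers them. The algebra behind Theorem \ref{t.dual} also remains valid. However, $|d(s)|\ge1$ in this range, so Lemma \ref{l.soft} fails. We have not proved Theorem \ref{t.kpz} for these values of $\nu$.

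\appendix
\section{The KPZ fixed point and its scattering transform}\label{s.fp}

Let $h:\R\to[-\infty,\infty)$ be upper semicontinuous, bounded above by $L(1+|x|)$ for some $L$, and not identically $-\infty$. Under $\PP_y$, let $B$ be a Brownian motion from $y$ with diffusion coefficient $2$. Put $\tau_\pm=\inf\{x\ge0:B(x)\le h(\pm x)\}$. For $A>0$, let $\mathcal R$ be the contour $A+e^{\pm\I\pi/4}\R_+$, oriented upward. Define
\begin{align*}
S_{s,x}(y)&=\int_{\mathcal R}e^{sz^3/3+xz^2+yz}\frac{dz}{2\pi\I}=s^{-1/3}e^{\frac{2x^3}{3s^2}-\frac{xy}s}\Ai\big(s^{-4/3}x^2-s^{-1/3}y\big),\\
S^\pm_{s,x}(y,v)&=\EE_y\big[S_{s,x-\tau_\pm}(B(\tau_\pm)-v);\,\tau_\pm<\infty\big],\\
K^h_s(x,u;x',v)&=\int_\R\Big(S^-_{s,-x}(y,u)S_{s,x'}(y-v)+S_{s,-x}(y-u)S^+_{s,x'}(y,v)-S^-_{s,-x}(y,u)S^+_{s,x'}(y,v)\Big)dy.
\end{align*}
Fix $x_1<\dots<x_p$ and $a_1,\dots,a_p$. By \cite{MQR21} (see also \cite[Section 1.1]{QR22}),
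\begin{equation}\label{e.mqr}
F_s(h):=\PP\big(\fh_s(x_i;h)\le a_i,\ 1\le i\le p\big)=\det\big(I-K_s^h+\one_{x<x'}e^{(x'-x)\partial^2}\big).
\end{equation}
The determinant is the Fredholm series on $\bigcup_i\{x_i\}\times(a_i,\infty)$. We also use two standard facts. See \cite[Section 4]{MQR21}, and the representation of $\fh$ by the directed landscape \cite{NQR20,DOV22}.
\begin{enumerate}
\item[(F1)] The function $(s,x)\mapsto\fh_s(x;h)$ is continuous for $s>0$. As $s\downarrow0$, $\fh_s(\cdot\,;h)\to h$ in the sense of hypographs.
\item[(F2)] The evolution commutes with $x\mapsto-x$. The variables $\sup(\fh_s(\cdot\,;h)+\tilde h)$ and $\sup(\fh_s(\cdot\,;\tilde h)+h)$ have the same law.
\end{enumerate}

From now on $h$ lies in the class $\UU_M$ of \eqref{e.class}, and constants are uniform over this class. In particular $h\le M$ and $h(x)\le C-x^2/C$. Put
$$H_\pm(y;z)=\EE_y\big[e^{zB(\tau_\pm)-z^2\tau_\pm};\,\tau_\pm<\infty\big],\qquad N_\pm(y;z)=e^{zy}-H_\pm(y;z),$$
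and for $\operatorname{Re}z<\operatorname{Re}w$ put
\begin{equation}\label{e.chi}
\chi_h(z,w)=\int_\R N_+(y;z)N_-(y;-w)\,dy.
\end{equation}

\begin{lemma}\label{l.chi}
The function $\chi_h(z,w)+1/(z-w)$ extends to an entire function, locally bounded uniformly over $\UU_M$. For $\operatorname{Re}z>\operatorname{Re}w$,
\begin{equation}\label{e.hit}
\chi_h(z,w)=-\int_\R\Big(H_-(y;-w)e^{zy}+e^{-wy}H_+(y;z)-H_-(y;-w)H_+(y;z)\Big)dy.
\end{equation}
For real $z_1<\dots<z_k<w_k<\dots<w_1$, let $B_i$ be independent two-sided Brownian motions with diffusion coefficient $2$ and $B_i(0)=u_i$, with slope $2z_i$ on $\R_+$ and $2w_i$ on $\R_-$. Then
\begin{equation}\label{e.km}
\int_{\R^k}\prod_ie^{(z_i-w_i)u_i}\,\PP(h<B_1<\dots<B_k)\,du=\det\big[\chi_h(z_i,w_j)\big]_{i,j=1}^k.
\end{equation}
\end{lemma}

\begin{proof}
Write $\tau=\tau_\pm$. For real $a,a'$ and $b>0$, the quantity $bB(\tau)+(a'+(a-b)^2)\tau$ is bounded above on $\{\tau<\infty\}$. Optional stopping therefore gives
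\begin{equation}\label{e.exp}
\EE_y\big[e^{aB(\tau)+a'\tau};\,\tau<\infty\big]\le Ce^{(a-b)y}.
\end{equation}
Thus $H_\pm(y;z)$ is entire in $z$. Locally uniformly in $z$, it decays faster than any exponential as $y\to+\infty$, and grows at most exponentially as $y\to-\infty$.

Let $x_*$ be a maximizer of $h$; by symmetry assume $0\le x_*\le2M$. Optional stopping at $\min(\tau_+,x_*)$ gives
$$N_+(y;z)=\EE_y\Big[e^{zB(x_*)-z^2x_*}-e^{zB(\tau_+)-z^2\tau_+}\one_{\tau_+<\infty};\ \tau_+>x_*\Big].$$
On this event $B(x_*)>-M$. So the Cauchy--Schwarz inequality and \eqref{e.exp} give $|N_+(y;z)|\le Ce^{-cy^2}$ for $y\le0$. It follows that
$$\chi_h(z,w)+\frac1{z-w}=\int_\R\big(N_+(y;z)N_-(y;-w)-\one_{y>0}\,e^{(z-w)y}\big)dy$$
is entire and locally bounded. For $\operatorname{Re}z>\operatorname{Re}w$, subtracting $1/(z-w)=\int_{-\infty}^0e^{(z-w)y}dy$ yields \eqref{e.hit}.

Now let $u_1<\dots<u_k$, and let $W_j$ be independent driftless motions from $u_j$. Switching paths at the first collision, as in Karlin and McGregor \cite{KM59}, shows that
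$$\det\Big[\EE_{u_j}\big[e^{z_iB(x)-z_i^2x};\tau_+>x\big]\Big]=\EE\Big[\det\big[e^{z_iW_j(x)-z_i^2x}\big];\ h<W_1<\dots<W_k\text{ on }[0,x]\Big].$$
Expand the last determinant, apply the Cameron--Martin formula on both sides, and let $x\to\infty$. On the right only the identity permutation survives, because motions with unordered drifts eventually cross. Hence
$$\det[N_+(u_j;z_i)]=\prod_ie^{z_iu_i}\,\PP(h<B_1<\dots<B_k\text{ on }\R_+).$$
The same holds on $\R_-$ with $N_-(u_j;-w_i)$. Multiply the two identities and integrate over $u_1<\dots<u_k$. Andr\'eief's identity gives \eqref{e.km}.
\end{proof}

\begin{proposition}\label{p.unique}
Let $h_0\in\UU_M$, and let $(\sigma,h)$ be a random element of $[0,\sT]\times\UU_M$. Suppose that for all $k$ and all real $z_1<\dots<z_k<w_k<\dots<w_1$,
\begin{equation}\label{e.minors}
\EE\Big[e^{-\sigma\sum_i(z_i^3-w_i^3)/3}\det\big[\chi_h(z_i,w_j)\big]\Big]=\det\big[\chi_{h_0}(z_i,w_j)\big].
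\end{equation}
Then $\EE F_{s-\sigma}(h)=F_s(h_0)$ for all $s>\sT$.
\end{proposition}

\begin{proof}
We first show that both sides are analytic in $s$, and then prove the identity for large $s$. Take $A=p+1$ in the definition of $\mathcal R$.

A motion from $y$ hits the line $Mj^2-jx$ with probability at most $e^{-j(y-Mj^2)}$. Optimizing in $j$ gives $\PP_y(\tau_\pm<\infty)\le Ce^{-c_1y_+^{3/2}}$ for some $c_1>0$. On $\mathcal R$ we have $\operatorname{Re}z\ge A$ and $\operatorname{Re}z^2\ge A^2$. Since $B(\tau_\pm)\le M$, it follows that
\begin{equation}\label{e.H}
|H_\pm(y;z)|\le Ce^{M|z|}\min\big(e^{Ay},e^{-c_1y_+^{3/2}}\big),\qquad z\in\mathcal R.
\end{equation}

Let $s$ range over a thin complex neighborhood of a compact subinterval of $(0,\infty)$. Let $x\in\{\pm x_i\}$ and $u,v\ge\min_ia_i$. We have $S^\pm_{s,x}(y,v)=\int_{\mathcal R}e^{sz^3/3+xz^2-vz}H_\pm(y;z)\frac{dz}{2\pi\I}$, so \eqref{e.H} gives
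$$|S^\pm_{s,x}(y,v)|\le Ce^{-Av}\min\big(e^{Ay},e^{-c_1y_+^{3/2}}\big).$$
For $y\le0$ the contour integral gives $|S_{s,x}(y)|\le Ce^{Ay}$. For $y\ge0$ the bound $|\Ai(\xi)|\le C|e^{-\frac23\xi^{3/2}}|$ gives $|S_{s,x}(y)|\le C\exp(C|\operatorname{Im}s|\,y^{3/2}+Cy)$. So if the neighborhood is thin enough,
$$|S_{s,x}(y-u)|\le Ce^{A(y-u)+\frac12c_1y_+^{3/2}}.$$
Therefore $K^h_s$ is analytic in $s$, and $|K_s^h(x_i,u;x_j,v)|\le Ce^{-A(u+v)}$.

Conjugate the full kernel in \eqref{e.mqr} by multiplying its $(i,j)$ block by $e^{iu-jv}$. The result, including the heat kernel term, is bounded by $Ce^{-u}$. By Hadamard's inequality the $k$-th term of the Fredholm series is at most $C^kk^{k/2}/k!$, uniformly over $\UU_M$. Hence $\EE F_{s-\sigma}(h)$ and $F_s(h_0)$ are real analytic in $s>\sT$, and the expectation may be taken term by term.

By Lemma \ref{l.chi}, both sides of \eqref{e.minors} become entire after multiplication by $\prod_{i,j}(z_i-w_j)$. So \eqref{e.minors} also holds for $z_i\in\mathcal R$ and $w_i\in-\mathcal R$. For such arguments, \eqref{e.H} bounds the integral of the modulus in \eqref{e.hit} by $e^{C(|z|^3+|w|^3)}$. On the other hand, $|e^{sz^3/3}|\le C_se^{-s|z|^3/5}$ on $\mathcal R$. Thus for $s\ge s_0(M)$, Fubini's theorem gives
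$$K_s^h(x,u;x',v)=-\int_{\mathcal R}\int_{\mathcal R}e^{sz^3/3+x'z^2-vz}\,e^{s\tilde z^3/3-x\tilde z^2-u\tilde z}\,\chi_h(z,-\tilde z)\,\frac{dz\,d\tilde z}{(2\pi\I)^2}.$$
By multilinearity, every minor of $K^h_s$ is then an absolutely convergent integral of a minor of $\chi_h$. So for $s\ge s_0(M)+\sT$, identity \eqref{e.minors} shows that the expectation of each minor of $K^h_{s-\sigma}$ is the corresponding minor of $K^{h_0}_s$. The integrand of each term of the Fredholm series is a linear combination of such minors, with coefficients built from the heat kernel. This proves the identity for large $s$, and hence for all $s>\sT$.
\end{proof}

\end{document}
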